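\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\po}{{\hspace*{-1ex}}{\bf .  }}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\begin{document}

\title{Disjoint minimal graphs\\ and a conjecture of Meeks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in any dimension, at most two nontrivial minimal graphs with zero boundary values can lie over pairwise disjoint domains, and that if there are two then both grow at least linearly. In dimension two this settles the graph connectedness conjecture of Meeks.
\end{abstract}

Let $\Omega\subset\R^n$, $n\geq 2$, be an open set and let $u\in C^2(\Omega)\cap C^0(\bar\Omega)$ satisfy
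\be\label{mse}
\mathrm{div}\bigg(\frac{Du}{W}\bigg)=0\;\;\mbox{in}\;\;\Omega,\;\;\;\mbox{where}\;\;W=\sqrt{1+|Du|^2},
\ee
together with $u=0$ on $\partial\Omega$. The set $\Omega$ may be disconnected, its boundary is arbitrary, and nothing is required of $u$ at infinity. A \emph{nodal domain} of $u$ is a connected component of $\{x\in\Omega: u(x)\neq 0\}$.

A harmonic function can have any number of nodal domains, but a solution of (\ref{mse}) cannot. Meeks conjectured that for $n=2$ the graph of $u$ has at most two nonplanar components, and at most one if $u$ has sublinear growth. This is the \emph{graph connectedness conjecture}; see the list of problems in \cite{MP}.

Meeks and Rosenberg \cite{MR} showed, in their work on the uniqueness of the helicoid, that the number of components is finite if the gradient is bounded. Li and Wang \cite{LW} removed that assumption and obtained a bound exponential in $n$. Spruck \cite{Sp} proved the planar conjecture under a strong form of sublinear growth; see also Weitsman \cite{We}. The best general bounds that we know of are due to Tkachev \cite{Tk}, namely, three for $n=2$ and $e(n+1)^2$ for arbitrary $n$. We show that the optimal bound is two in every dimension.
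\vspace{1.5ex}

In what follows, $B_R\subset\R^n$ is the closed ball of radius $R$ about the origin and $|G|$ is the Lebesgue measure of $G\subset\R^n$.

\begin{theorem}\po\label{main}
A solution $u$ of (\ref{mse}) that vanishes on $\partial\Omega$ has at most two nodal domains. If it has two, then each nodal domain $G$ satisfies
\be\label{growth}
\liminf_{R\to\infty}\frac{1}{R}\sup_{G\cap B_R}|u|>0
\;\;\;\mbox{and}\;\;\;
\liminf_{R\to\infty}\frac{|G\cap B_R|}{R^n}>0.
\ee
\end{theorem}

Any component of $\Omega$ where $u$ is not identically zero contains a nodal domain, so both parts of the conjecture follow. In fact, if $u$ is sublinear on one nodal domain, even only along a sequence of radii, then there is no other. The case $\Omega=\R^n$ is allowed, and hence a horizontal hyperplane cuts an entire minimal graph into at most two pieces.

\begin{example}\po
{\em The function $u=x_1$ has two nodal domains and linear growth, so the number two and the rates in (\ref{growth}) are optimal. The bound is also attained by the nonflat entire graph of Bombieri, De Giorgi and Giusti \cite{BDG}. The half catenoid $u=\cosh^{-1}|x|$ over $\{|x|>1\}\subset\R^2$ shows that the growth can be sublinear when there is only one nodal domain.}
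\end{example}

The proof rests on the Korevaar--Simon method \cite{Ko}, which Dajczer and de Lira \cite{DL} adapted to Killing graphs lying in unbounded regions. In that method one maximizes $\chi W$ for a cutoff $\chi$ that depends on the height, and the convexity of $\chi$ in the vertical direction pays for the horizontal localization. Up to a constant factor, $W$ is the reciprocal of the distance from the graph to an infinitesimally close vertical translate. We replace the translate by \emph{another graph}, and maximize
$$
\frac{\chi(X)\chi(Y)}{|X-Y|^2}
$$
with $X$ under one graph and $Y$ under the other.

Minimizing the distance between two minimal hypersurfaces goes back to Frankel \cite{Fr}. Weighted distances appear in Ilmanen's localized avoidance principle (see Appendix C in \cite{CCMS}), and coupling two points by a reflection is a familiar device in two-point maximum principles \cite{An}. The estimate below plays here the role that the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} plays for harmonic functions.
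\vspace{1.5ex}

Let $z$ be the last coordinate of $\R^{n+1}=\R^n\times\R$, let ${\sf e}=\partial/\partial z$ and $\R^{n+1}_+=\{z>0\}$. We call a continuous function $u_i\colon\R^n\to[0,\infty)$ \emph{admissible} if $\Omega_i=\{u_i>0\}$ is nonempty and $u_i$ solves (\ref{mse}) in $\Omega_i$. Its graph $\Sigma_i$ over $\Omega_i$ is the boundary in $\R^{n+1}_+$ of the closed set
$$
E_i=\{(x,z): x\in\bar\Omega_i,\; 0\leq z\leq u_i(x)\}.
$$
For two admissible functions with $\bar\Omega_1\cap\bar\Omega_2=\emptyset$ we set
$$
f(X,Y)=\frac{z(X)z(Y)}{|X-Y|^2}\;\;\;\mbox{and}\;\;\;
F_{12}=\sup_{E_1\times E_2}f\in(0,+\infty].
$$
Notice that $f$ is invariant under dilations, and that $1+1/(2f)$ is the hyperbolic cosine of the distance from $X$ to $Y$ in the hyperbolic metric $z^{-2}\<\,,\,\>$ of $\R^{n+1}_+$.

\begin{theorem}\po\label{est}
Let $u_1,u_2$ be admissible with $\bar\Omega_1\cap\bar\Omega_2=\emptyset$, and let $F=F_{12}$.
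\begin{itemize}
\item[(i)] If $F=+\infty$, then $R^{-1}\sup_{B_R}u_i\to+\infty$ as $R\to\infty$ for $i=1,2$.
\item[(ii)] If $F<+\infty$, there is $C=C(n,F)$ with the following property. For any $F'<F$ and every sufficiently large $R$ there are $X\in E_1$ and $Y\in E_2$ such that
$$
|X|,|Y|\leq CR,\;\;\;\; z(X),z(Y)\geq R/C\;\;\;\mbox{and}\;\;\; f(X,Y)\geq F'.
$$
\end{itemize}
\end{theorem}

It will be essential that $C$ does not depend on $F'$.
\vspace{1.5ex}

\noindent\emph{Proof:} We dilate $E_1,E_2$ by the factor $1/R$ and keep the same notation. Let $\D\subset\{z\geq 0\}$ be a compact convex set and $\chi$ a smooth function on $\R^{n+1}$ that is nonnegative on $\D$. Both will be chosen later. Since $E_1$ and $E_2$ are closed and disjoint, the function
$$
U(X,Y)=\frac{\chi(X)\chi(Y)}{|X-Y|^2}
$$
attains a maximum on $(E_1\cap\D)\times(E_2\cap\D)$ whenever this set is nonempty.

We first compute at a positive maximum $(X,Y)$ with both points in the interior of $\D$. Set
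$$
d=|X-Y|,\;\;\;\omega=(X-Y)/d,\;\;\;\alpha=\chi(X),\;\;\;\beta=\chi(Y).
$$
The gradients of $U$ in $X$ and in $Y$ are positive multiples of
\be\label{normals}
V_1=D\chi(X)-\frac{2\alpha}{d}\,\omega\;\;\;\mbox{and}\;\;\;
V_2=D\chi(Y)+\frac{2\beta}{d}\,\omega.
\ee
Assume that neither vanishes. Then $X\in\Sigma_1$, $Y\in\Sigma_2$, and $N_i=V_i/|V_i|$ is normal to $\Sigma_i$. A point that is moved downwards stays in $E_i$, and thus
\be\label{up}
\<N_i,{\sf e}\>\geq 0,\;\;\; i=1,2.
\ee
We claim that
\be\label{key}
\frac{\Delta\chi(X)}{\chi(X)}+\frac{\Delta\chi(Y)}{\chi(Y)}
\leq\frac{32\,m^2}{|V_1|^2}\;\;\;\mbox{where}\;\;\; m=\max_\D|D^2\chi|.
\ee
Here $|D^2\chi|$ is the operator norm, and $\nabla$ and $\Delta$ denote the gradient and the Laplacian of $\Sigma_1$ at $X$ and of $\Sigma_2$ at $Y$.

Let $\sigma$ be the linear reflection in the hyperplane $\omega^\perp$. We have
$$
\sigma V_1-V_2=D\chi(X)-D\chi(Y)+\frac{2}{d}\big(\alpha-\beta-d\<D\chi(X),\omega\>\big)\omega.
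$$
Taylor's formula on the segment from $X$ to $Y$ gives $|\sigma V_1-V_2|\leq 2md$, and hence
\be\label{angle}
|\sigma N_1-N_2|\leq\frac{4md}{|V_1|}\cdot
\ee
By rotating $\sigma N_1$ into $N_2$ in a plane containing both, we obtain orthonormal bases $\{v_j\}$ of $T_X\Sigma_1$ and $\{w_j\}$ of $T_Y\Sigma_2$ such that
$$
\sum_{j=1}^n|\sigma v_j-w_j|^2=|\sigma N_1-N_2|^2.
$$
Set $p_j=\<v_j,\omega\>$ and $q_j=\<w_j,\omega\>$. Since $V_1$ and $V_2$ are normal, it holds that
$$
v_j(\log\chi)=2p_j/d\;\;\;\mbox{and}\;\;\;w_j(\log\chi)=-2q_j/d.
$$
Move $X$ and $Y$ simultaneously along the geodesics of $\Sigma_1$ and $\Sigma_2$ with velocities $v_j$ and $w_j$, and sum over $j$ the second derivatives of $\log U$. By minimality, the accelerations in $\R^{n+1}$ of each of the two points add up to zero. Therefore,
$$
0\geq\frac{\Delta\chi(X)}{\alpha}+\frac{\Delta\chi(Y)}{\beta}
-\frac{2}{d^2}\sum_{j=1}^n\Big(2p_j^2+2q_j^2+|v_j-w_j|^2-2(p_j-q_j)^2\Big).
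$$
Using that
$$
|v_j-w_j|^2=|\sigma v_j-w_j|^2+(p_j-q_j)^2-(p_j+q_j)^2,
$$
we see that the $j$-th term of the sum is exactly $|\sigma v_j-w_j|^2$. Now (\ref{key}) follows from (\ref{angle}).
\vspace{1.5ex}

To prove (i), fix $T\geq 1$ and take the Korevaar--Simon cutoff
$$
\chi=e^{K\phi}-1,\;\;\;\;\phi=\frac{z}{T}-|x|^2,\;\;\;\; K=12nT^2,
$$
on $\D=\{\phi\geq 0,\; z\leq T\}$. On this set $|x|\leq 1$, $\phi\leq 1$ and $|D\phi|\leq 3$. We show that there is $U_0=U_0(n,T)$ such that a maximum with $U\geq U_0$ cannot have both points in the interior of $\D$.

Suppose otherwise, and let $L=\max_\D|D\chi|$. From $\alpha\beta=Ud^2$ and $|\alpha-\beta|\leq Ld$ we get $\alpha/d,\,\beta/d\geq\sqrt U-L$. If $U_0$ is large, then (\ref{normals}) yields
$$
|V_1|,|V_2|\geq\sqrt U\;\;\;\mbox{and}\;\;\;
|N_1+N_2|\leq|N_1+\omega|+|N_2-\omega|\leq\frac{1}{8T}\cdot
$$
It follows from (\ref{up}) that $0\leq\<N_i,{\sf e}\>\leq 1/(8T)$. Thus, at both points,
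$$
|\nabla\phi|\geq\<\nabla\phi,{\sf e}\>
=\frac{1}{T}-\<D\phi,N_i\>\<N_i,{\sf e}\>\geq\frac{1}{2T}\cdot
$$
On a minimal hypersurface $\Delta\phi$ is the trace of $D^2\phi$ on the tangent space, so $\Delta\phi\geq-2n$. Hence,
$$
\Delta\chi=Ke^{K\phi}(K|\nabla\phi|^2+\Delta\phi)\geq nKe^{K\phi}\geq\chi.
$$
Then (\ref{key}) gives $2\leq 32m^2/U$, which is false for $U_0$ large. We also require that $U_0\geq 4e^{2K}$.

Since $F=+\infty$, before dilating we can fix $X_0\in E_1$ and $Y_0\in E_2$ with $f(X_0,Y_0)>U_0$. For $R$ large the points $X_0/R$ and $Y_0/R$ belong to $\D$, and
$$
\lim_{R\to\infty}U(X_0/R,Y_0/R)=(K/T)^2f(X_0,Y_0)>U_0.
$$
So for all large $R$ the maximum of $U$ exceeds $U_0$. As $\chi$ vanishes where $\phi=0$, one of the two points of a maximum has height $T$. Moreover, $d^2\leq e^{2K}/U_0\leq 1/4$, and thus the other has height at least $T/2$. In the original scale this says that $\sup_{B_R}u_i\geq TR/2$ for $i=1,2$ and all large $R$. Since $T$ is arbitrary, (i) follows.
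\vspace{1.5ex}

To prove (ii), we begin with the geometry of any pair $X=(x,a)\in E_1$ and $Y=(y,b)\in E_2$ with $f(X,Y)\geq F/2$. From $(a-b)^2\leq d^2\leq 2ab/F$ we obtain
\be\label{ratio}
\frac{a}{b}+\frac{b}{a}\leq\Lambda=2+\frac{2}{F}\;\;\;\mbox{and then}\;\;\;
\frac{a}{d},\,\frac{b}{d}\leq\sqrt{\Lambda F}.
\ee
Let $h=\min\{a,b\}$. We have $(x,h)\in E_1$ and $(y,h)\in E_2$, so the definition of $F$ gives $|x-y|\geq h/\sqrt F$. The vectors
$$
V_1^0={\sf e}-\frac{2a}{d}\,\omega\;\;\;\mbox{and}\;\;\;
V_2^0={\sf e}+\frac{2b}{d}\,\omega
$$
satisfy $|V_i^0|^2=1+4f(X,Y)\in[1,1+4F]$. Their horizontal parts have length at least
$$
\frac{2h|x-y|}{d^2}\geq\frac{\sqrt F\,h^2}{ab}\geq\frac{\sqrt F}{\Lambda}\cdot
$$
Hence the horizontal part of $V_i^0/|V_i^0|$ has length at least $2c$, where $c>0$ depends only on $F$.

Choose $K=K(n,F)>0$ such that
$$
2Kc^2-4\sqrt{2M}-2n\geq 1,\;\;\;\mbox{where}\;\; M=K+1.
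$$
For $0<\varepsilon\leq 1/(4M)$ we now take
$$
\chi=z(1+\varepsilon\eta),\;\;\;\;\eta=1+Kz-|x|^2,
$$
on $\D=\{0\leq z\leq 1,\;\eta\geq-M\}$. On this set $|\eta|\leq M$, $|x|^2\leq 2M$ and $\chi\leq 2$, and
$$
U=(1+\varepsilon\eta(X))(1+\varepsilon\eta(Y))f(X,Y).
$$
Before dilating, fix $X_0\in E_1$ and $Y_0\in E_2$ with $(1+\varepsilon)^2f(X_0,Y_0)>F$. Evaluating $U$ at $(X_0/R,Y_0/R)$ shows that the maximum of $U$ exceeds $F$ for all large $R$. Thus, at a maximum $(X,Y)$,
\be\label{almost}
f(X,Y)\geq(1+\varepsilon M)^{-2}F\geq F/2.
\ee
Neither point has height zero. Neither lies on $\{\eta=-M\}$, since that would give $U\leq(1-\varepsilon M)(1+\varepsilon M)F<F$.

Suppose that both heights are less than $1$, so that both points are interior to $\D$. By (\ref{normals}) and (\ref{ratio}) there is $C_1=C_1(n,F)$ such that
$$
|V_i-V_i^0|\leq C_1\varepsilon\;\;\;\mbox{and}\;\;\; m\leq C_1\varepsilon.
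$$
If $\varepsilon$ is small in terms of $n$ and $F$, then $|V_i|\geq 1/2$ and the horizontal part of $N_i$ has length at least $c$. The latter means that $|\nabla z|\geq c$. Since $\Delta z=0$, at both points we have
$$
\Delta\chi=\varepsilon\big(2\<\nabla z,\nabla\eta\>+z\Delta\eta\big)
\geq\varepsilon\big(2K|\nabla z|^2-4|x|-2n\big)\geq\varepsilon.
$$
Then (\ref{key}) gives $\varepsilon\leq 128\,C_1^2\varepsilon^2$, which is false for $\varepsilon$ small.

We conclude that one of the points has height $1$, and by (\ref{ratio}) the other has height at least $1/\Lambda$. The set $\D$ depends only on $n$ and $F$. Given $F'<F$, we take $\varepsilon$ so small that also $(1+\varepsilon M)^{-2}F\geq F'$, and (ii) follows from (\ref{almost}) after undoing the dilation. \hfill $\square$
\vspace{2ex}

\noindent\emph{Proof of Theorem \ref{main}:} To a nodal domain $G_i$ we associate the function $u_i$ that equals $(|u|-c_i)^+$ on $G_i$ and zero elsewhere, where $0<c_i<\sup_{G_i}|u|$. It is admissible and $\bar\Omega_i\subset G_i$. Thus it suffices to prove (\ref{growth}) for two admissible functions with disjoint supports, and to show that there cannot be three with pairwise disjoint supports.

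We need two standard estimates. The unit vector field $(-Du_i,1)/W$ on $\Omega_i\times\R$ is divergence free and normal to $\Sigma_i$. Let $\mathbb{B}_r$ be a closed ball of radius $r$ contained in $\R^{n+1}_+$. The divergence theorem on $E_i\cap\mathbb{B}_r$ gives, for almost every $r$,
\be\label{area}
\mathrm{Area}(\Sigma_i\cap\mathbb{B}_r)\leq\mathrm{Area}(E_i\cap\partial\mathbb{B}_r)\leq C_nr^n.
\ee
If the center lies on $\Sigma_i$, the monotonicity formula bounds the left hand side from below by a positive multiple of $r^n$. Integrating in $r$, we obtain
\be\label{vol}
\mathrm{Vol}(E_i\cap\mathbb{B}_r)\geq c_nr^{n+1},\;\;\; c_n>0.
\ee

Suppose that there are at least two functions. In either case of Theorem \ref{est} there is $c\in(0,1)$ such that $\sup_{B_R}u_i\geq cR$ for all large $R$. Each $u_i$ vanishes somewhere, so for large $R$ there is a point of $\Sigma_i$ over $B_R$ at height $cR$. Applying (\ref{vol}) at that point with $r=cR/2$ and projecting to $\R^n$, we find that
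\be\label{density}
\liminf_{R\to\infty}R^{-n}|\Omega_i\cap B_R|>0.
\ee
This proves (\ref{growth}).
\vspace{1.5ex}

From now on we assume that there are three functions $u_1,u_2,u_3$. We will take limits under maps
$$
T_k(X)=(X-t_k{\sf e})/R_k,\;\;\; R_k\to\infty,
$$
of two kinds. Either $t_k=0$ and we work in $\mathcal{O}=\R^{n+1}_+$, or $t_k/R_k\to+\infty$ and we work in $\mathcal{O}=\R^{n+1}$. Minimal graphs are stable, and (\ref{area}) bounds their area locally. After passing to a subsequence, $T_k\Sigma_i$ converges to a stationary integral varifold in $\mathcal{O}$, whose support we call $S_i$. By the monotonicity formula, $T_k\Sigma_i\to S_i$ also as closed subsets of $\mathcal{O}$ (in the sense of Kuratowski). We may assume that $T_kE_i$ converges in that sense to a closed set $E_i^\infty\supset S_i$.

Let $S$ be one of the sets $S_i$ or a union of them. It is the support of a limit of embedded stable minimal hypersurfaces, and the following facts apply.
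\begin{itemize}
\item[(a)] (Schoen and Simon \cite{SS}.) The set $S$ is a smooth embedded minimal hypersurface away from a closed singular set, which is empty if $n\leq 6$ and has Hausdorff dimension at most $n-7$ otherwise. A point with a tangent cone supported in a hyperplane is regular. In particular, so is any point of $S$ on the boundary of an open ball that is disjoint from $S$, because a stationary cone of codimension one contained in a half-space is supported in a hyperplane.
\item[(b)] (Ilmanen \cite{Il}, Theorem A.) If the support of a stationary integral $n$-varifold in an open subset of $\R^{n+1}$ is connected and its singular set has $(n-2)$-dimensional Hausdorff measure zero, then its regular part is connected.
\end{itemize}
A small ball about a point of $E_i^\infty\setminus S_i$ meets $T_kE_i$ but not $T_k\Sigma_i$ when $k$ is large. Since also $S_i$ has measure zero, we have:
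\begin{itemize}
\item[(c)] Each point of $E_i^\infty\setminus S_i$ has a neighborhood contained in $T_kE_i$ for all large $k$. Consequently, if $E_i^\infty$ contains an open set $Q$, then almost every point in the projection of $Q$ to $\R^n$ belongs to $\Omega_i/R_k$ for all large $k$.
\end{itemize}

We first claim that $F_{ij}<+\infty$ for all $i\neq j$. Suppose, say, that $F_{12}=+\infty$. By part (i) of Theorem \ref{est} we can choose $T_k$ of the second kind such that both $T_k\Sigma_1$ and $T_k\Sigma_2$ meet the closed unit ball. The limit of $T_k(\Sigma_1\cup\Sigma_2)$ is stationary in $\R^{n+1}$ and has Euclidean area growth by (\ref{area}). Hence it has a tangent cone at infinity; see \cite{Si}. By a diagonal argument, we can replace $T_k$ by another sequence of the second kind for which $S=S_1\cup S_2$ is a cone and $0\in S_1\cap S_2$.

A cone is connected, so the regular part of $S$ is connected by (a) and (b). Let $Q$ be a component of $\R^{n+1}\setminus S$. A point of $S$ nearest to a given point of $Q$ lies in $\partial Q$ and is regular by (a). The regular points that lie in $\partial Q$ form an open and closed subset of the regular part, and thus $\partial Q$ contains all of it. Since $S$ has only two sides near a regular point, it follows that $\R^{n+1}\setminus S$ has at most two components.

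By (\ref{vol}), both $E_1^\infty$ and $E_2^\infty$ have positive volume. By (c), each of them contains a component of $\R^{n+1}\setminus S$, and they cannot contain the same one. Therefore they cover $\R^{n+1}$, and almost every point of $\R^n$ belongs to $(\Omega_1\cup\Omega_2)/R_k$ for all large $k$. Then $R_k^{-n}|\Omega_3\cap B_{R_k}|\to 0$. This contradicts (\ref{density}) and proves the claim.
\vspace{1.5ex}

We now fix one limit of the first kind for all three graphs. Our second claim is that, for each pair $i\neq j$, one of the sets $S_i,S_j$ contains $\Pi\cap\R^{n+1}_+\neq\emptyset$ for some nonvertical hyperplane $\Pi$.

Consider the pair $1,2$. The inequality $z(X)z(Y)\leq F_{12}|X-Y|^2$ passes to $E_1^\infty\times E_2^\infty$. Part (ii) of Theorem \ref{est}, applied with $R=R_k$ and with $F'$ tending slowly enough to $F_{12}$, provides pairs that stay in a compact subset of $\R^{n+1}_+$ after dilation. Hence equality holds for some $X\in E_1^\infty$ and $Y\in E_2^\infty$. In other words, the hyperbolic distance $\delta$ between these two sets is positive and is attained at $(X,Y)$. The two points are not interior to the respective sets, so $X\in S_1$ and $Y\in S_2$ by (c). They are regular by (a), since hyperbolic balls are Euclidean balls.

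Let $Z$ be the midpoint of the hyperbolic geodesic from $X$ to $Y$. Take small neighborhoods of $X$ in $S_1$ and of $Y$ in $S_2$, and let $S_1^t$ and $S_2^t$ be their hyperbolic parallel hypersurfaces at distance $t\in[0,\delta/2]$ in the direction of $Z$. They are smooth, because a minimizing geodesic has no focal points in its interior.

In Euclidean terms, each family moves with velocity $z\nu$, where $\nu$ is its unit normal. Let $H\nu$ be the Euclidean mean curvature vector and $A$ the Euclidean second fundamental form. Then
$$
\partial_tH=\Delta z+|A|^2z=H\<\nu,{\sf e}\>+|A|^2z
\;\;\;\mbox{and}\;\;\;\partial_tz=z\<\nu,{\sf e}\>,
$$
and therefore
\be\label{flow}
\partial_t(H/z)=|A|^2.
\ee
Since $H=0$ for $t=0$, both families have $H\geq 0$.

The hypersurfaces $S_1^{\delta/2}$ and $S_2^{\delta/2}$ are tangent at $Z$ with opposite normals. Near $Z$, each lies on the side of the other into which the normal of that other one points, for otherwise the distance from $S_1$ to $S_2$ would be less than $\delta$. By the strong maximum principle they coincide and are minimal near $Z$. It follows from (\ref{flow}) that $A=0$ on $S_1$ near $X$ and on $S_2$ near $Y$.

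Thus $S_i$ contains an open piece of a hyperplane $\Pi_i$ for $i=1,2$. By (a), the singular set of $S_i$ does not disconnect $\Pi_i\cap\R^{n+1}_+$. The regular part of $S_i$ is analytic and $S_i$ is closed, so that $\Pi_i\cap\R^{n+1}_+\subset S_i$. If $\Pi_1$ and $\Pi_2$ were both vertical, they would contain pairs of points at a fixed Euclidean distance and at arbitrarily large heights, contrary to $F_{12}<+\infty$. This proves the second claim.
\vspace{1.5ex}

Applying the claim to the three pairs, we see that at least two of the sets, say $S_1$ and $S_2$, contain the part in $\R^{n+1}_+$ of a nonvertical hyperplane. The open region between $\{z=0\}$ and that part lies in $E_i^\infty$, and its projection contains an open half-space $P_i\subset\R^n$. By (c), almost every point of $P_i$ belongs to $\Omega_i/R_k$ for all large $k$. In particular $P_1$ and $P_2$ are disjoint, so the complement of their union lies in a slab. Hence there is a constant $C_2$ such that
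$$
\limsup_{k\to\infty}\frac{|\Omega_3\cap B_{rR_k}|}{(rR_k)^n}\leq\frac{C_2}{r}
\;\;\;\mbox{for all}\;\; r>0.
$$
For $r$ large this contradicts (\ref{density}), and the proof is complete. \hfill $\square$

\begin{remark}\po
{\em For $n\leq 6$ all the limits above are smooth and (b) is not needed. In the case $n=2$ of the conjecture, the curvature estimate for stable minimal surfaces can be used in place of (a).}
\end{remark}

\end{document}
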